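\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Zcal}{\mathcal Z}

\begin{document}
\title[Superlinear resonance counting]{Superlinear resonance counting for convex cocompact surfaces and geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove superlinear lower bounds on the number of resonances in a strip for a class of convex cocompact hyperbolic surfaces. If the traces of the group are integers and its limit set has dimension $\delta>3/4$, an explicit strip contains at least $cT^{2\delta-1/2}$ resonances up to height $T$. Superlinear growth passes to every convex cocompact surface containing such a piece. It also passes to the Pollicott--Ruelle resonances of every closed oriented surface of curvature at most $-1$ containing one, with no pinching condition.
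\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma\subset PSL_2(\RR)$ be convex cocompact. By this we mean that $\Gamma$ is discrete, finitely generated, non-elementary and not cocompact, and that all its nontrivial elements are hyperbolic. Let $\delta\in(0,1)$ be the dimension of its limit set. The resolvent $(\Delta-s(1-s))^{-1}$ of $\Gamma\backslash\HH$ continues meromorphically from $\Re s>1$ to $\mathbb C$, and its poles are the resonances. We count them with multiplicity:
$$N_\Gamma(\sigma,T)=\#\{\text{resonances } s:\ \Re s>\sigma,\ |\Im s|\le T\}.$$
The geodesic flow on $\Gamma\backslash\HH$ is a model open hyperbolic system. Each non-real resonance $s$ gives a Pollicott--Ruelle resonance $i(s-1)$ of this flow with at least the same multiplicity \cite{GHW}. A lower bound for $N_\Gamma$ is therefore also a lower bound for Pollicott--Ruelle resonances.

Zworski \cite{Zw} proved that $N_\Gamma(\sigma,T)=O(T^{1+\delta})$. The fractal Weyl conjecture predicts that this is sharp when $\sigma$ is negative enough, see \cite{GLZ}. The known lower bounds, due to Guillop\'e--Zworski \cite{GZ99} and, for general Axiom A flows, to Jin--Tao \cite{JT}, have size $T^{1-\epsilon}$. Jin and Tao conjecture a linear bound. Linear growth is what a single closed geodesic already produces, so none of these bounds detects the fractal nature of the trapped set. To our knowledge, no superlinear lower bound in a strip has been published for any convex cocompact hyperbolic surface.

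We prove such bounds, with a power gain and at all large heights.

\begin{defi}
A convex cocompact group is of \emph{arithmetic type} if there is a totally real number field $F\subset\RR$ such that the trace $x$ of every element lies in the ring of integers $\mathcal O_F$, and $|\iota(x)|\le2$ for every embedding $\iota:F\to\RR$ other than the inclusion.
\end{defi}

This covers all groups with integer traces. It also covers all convex cocompact subgroups of Fuchsian groups derived from quaternion algebras.

\begin{thm}\label{t:thin}
Let $\Gamma$ be of arithmetic type with $\delta>1/2$. For every $\sigma<\frac\delta2-\frac14$ there is $c>0$ such that for all large $T$,
\begin{equation}\label{e:thin}
N_\Gamma(\sigma,T)\ge c\,T^{2\delta-\frac12}.
\end{equation}
\end{thm}

The exponent exceeds $1$ when $\delta>3/4$, and it comes arbitrarily close to $3/2$ in examples. An explicit group with $\delta>3/4$ is
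\begin{equation}\label{e:star}
\Gamma_\star=\left\langle\begin{pmatrix}3&-1\\1&0\end{pmatrix},\ \begin{pmatrix}0&2+\sqrt3\\-2+\sqrt3&3\end{pmatrix}\right\rangle,
\end{equation}
whose quotient is a torus with one funnel, see Section \ref{s:examples}.

Only a part of the surface needs to be arithmetic.

\begin{thm}\label{t:contain}
Let $\Gamma$ be any convex cocompact group. Assume that it has a convex cocompact subgroup $\Gamma'$ of arithmetic type whose limit set has dimension $\delta'>3/4$. Then there are $\sigma\in\RR$, $\theta>1$ and $c>0$ such that for all large $T$,
\begin{equation}\label{e:super}
N_\Gamma(\sigma,T)\ge c\,T^\theta.
\end{equation}
If $\delta'\ge5/6$, one can take $\theta=\frac12+\frac{2\delta'-1}{1+2(\delta-\delta')}$.
\end{thm}

With $\Gamma'=\Gamma_\star$, this gives superlinear growth on a submanifold of codimension three in every Teichm\"uller space of convex cocompact surfaces of positive genus.

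The rest of the surface may also have variable curvature. For a closed negatively curved surface, let $X$ generate the geodesic flow, put $P=-iX$, and let $\Res(P)$ be the set of Pollicott--Ruelle resonances with multiplicity, in the convention of \cite{JT}.

\begin{thm}\label{t:closed}
Let $\Sigma$ be a smooth closed oriented surface of curvature at most $-1$. Assume that the convex core of $\Gamma'\backslash\HH$ immerses isometrically in $\Sigma$, for some $\Gamma'$ of arithmetic type with $\delta'>3/4$. Then there are $\beta,c>0$ and $\theta>1$ such that for all large $T$,
$$\#\{\mu\in\Res(P):\ \Im\mu>-\beta,\ |\Re\mu|\le T\}\ge c\,T^\theta.$$
If $\delta'>5/6$, one can take any $\theta<\frac12+\frac{2\delta'-1}{3-2\delta'}$.
\end{thm}

The curvature is not bounded from below here, so the bands of the spectrum may overlap.

Our last result concerns a dense set of surfaces. Call $\Gamma$ \emph{algebraic} if all its traces are algebraic numbers. Let $G(\Gamma)$ be the infimum of the numbers $g$ such that only finitely many resonances have $\Re s>g$. Jakobson--Naud \cite{JN12} conjecture that $G(\Gamma)=\delta/2$.

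\begin{thm}\label{t:dichotomy}
For every algebraic convex cocompact group $\Gamma$, at least one of the following holds:
\begin{itemize}
\item $G(\Gamma)\ge\delta/2$;
\item the bound \eqref{e:super} holds for some $\sigma\in\RR$, $\theta>1$ and $c>0$.
\end{itemize}
\end{thm}

These results fall short of the fractal Weyl conjecture. They do not reach the exponent $1+\delta$, and they give no unconditional superlinear bound for a typical surface.

\subsection{Previous works and the method of the proof}
The upper bound of \cite{Zw} was localized to unit windows by Guillop\'e--Lin--Zworski \cite{GLZ}. It was improved in the right part of the strip by Naud \cite{Na} and Dyatlov \cite{Dy}, and recently by Cunningham \cite{Cu} and Soares \cite{So}.

For contact Anosov flows, Datchev--Dyatlov--Zworski \cite{DDZ} proved the sharp upper bound. Faure--Tsujii \cite{FT} proved a Weyl law for isolated bands, which requires a pinching condition; see also \cite{CG}. Without pinching, the available lower bound is the sublinear one of \cite{JZ,JT}.

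The closest earlier work is that of Jakobson--Naud \cite{JN10}. For subgroups of arithmetic groups with $\delta>3/4$, they found a sequence of unit discs, in a logarithmic neighbourhood of the critical line, such that the disc at height $T$ contains at least $T^{2\delta-3/2-\epsilon}$ resonances. The threshold $3/4$ and the underlying mechanism are theirs. Multiplicities in the length spectrum make the wave trace too large to come from a few resonances with $\Re s\le1/2$. The line $\Re s=\delta/2-1/4$ is their lower bound for $G(\Gamma)$ in the arithmetic case \cite{JN12}. For closed surfaces, this use of multiplicities goes back to Selberg, see \cite{He,LS}.

The argument of \cite{JN10} bounds the mean square of the wave trace over frequencies. This is compatible with the resonances lying in a few discs, and the resulting bound on their total number is sublinear. To count resonances one needs the $L^1$ norm in frequency. Theorem \ref{t:thin} gains a full factor $T$ in this way, and it holds in a fixed strip.

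We bound the $L^1$ norm by duality, in two ways.

For Theorem \ref{t:thin} we test the trace formula with the functions $\exp(4\pi i\alpha\cosh(\tau/2))$. For suitable $\alpha$, such a function stays near $1$ on all lengths $\tau$ of closed geodesics. This is the basic property of Meyer's harmonious sets \cite{Me}. On the other hand, the curvature of the phase makes its Fourier transform uniformly small.

For the threshold $3/4$ in Theorems \ref{t:contain} and \ref{t:closed}, and for Theorem \ref{t:dichotomy}, we show that the lengths of an algebraic group satisfy $\Lambda(2k)$ inequalities in the sense of Rudin \cite{Ru}, for every $k$ and with a polynomial loss in the length.

In both arguments, positivity of the trace formula lets us discard all other closed geodesics.

\subsection{Organization of the paper}
Section \ref{s:prelim} collects the trace formulae and puts them in a common form. Section \ref{s:explicit} proves the lower bound with an explicit exponent. Section \ref{s:mult} proves a general criterion for superlinear growth in terms of length multiplicities. The four theorems are deduced in Section \ref{s:proofs}. Section \ref{s:further} contains examples and comments on the fractal Weyl law.

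\section{Setup and Preliminaries}\label{s:prelim}

We write $\langle x\rangle=(1+x^2)^{1/2}$. Constants $c,C>0$ may change from line to line, but they never depend on the large time parameter $t$. We fix $\phi\in C_c^\infty((-1,1))$ with $0\le\phi\le1$ and $\phi=1$ on $[-\frac12,\frac12]$. For $f\in C_c^\infty(\RR)$ we put
$$\tilde f(z)=\int f(\tau)e^{z\tau}\,d\tau.$$

\subsection{Trace pairs}
Let $\mm$ be a locally finite nonnegative measure on $(0,\infty)$, and let $\Zcal\subset\mathbb C$ be a set with multiplicities. Put
$$N(\sigma,T)=\#\{z\in\Zcal:\ \Re z>\sigma,\ |\Im z|\le T\}.$$

\begin{defi}
We call $(\mm,\Zcal)$ a \emph{trace pair} with parameters $p>0$, $g\in\RR$ and $b>0$ if the following hold.
\begin{itemize}
\item[(T1)] Every $z\in\Zcal$ has $\Re z\le p$, and all but finitely many have $\Re z\le g$.
\item[(T2)] For every $\sigma$ and all $T\ge1$ we have $N(\sigma,T)\le C_\sigma T^b$.
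\item[(T3)] There is an integer $d$ such that for all $A\ge1$, $t\ge2$ and $f\in C_c^\infty((t-1,t+1))$,
$$\Big|\int f\,d\mm-\sum_{z\in\Zcal,\ \Re z>-A}\tilde f(z)\Big|\le C_Ae^{-(A-1)t}\|f\|_{C^d}.$$
\end{itemize}
\end{defi}

For $\lambda\in\RR$ define
$$u_t(\lambda)=\int\phi(\tau-t)e^{-i\lambda\tau}\,d\mm(\tau).$$
By (T3) and integration by parts, for all $A\ge1$ and $J\ge0$,
\begin{equation}\label{e:ut}
|u_t(\lambda)|\le C_{A,J}\sum_{\Re z>-A}e^{t\Re z}\langle\lambda-\Im z\rangle^{-J}+C_Ae^{-(A-1)t}\langle\lambda\rangle^d.
\end{equation}
Take $A=1$ and $\lambda=0$, and use (T1), (T2) and $\mm\ge0$. This gives
\begin{equation}\label{e:mass}
|u_t(\lambda)|\le u_t(0)\le Ce^{pt}\quad\text{for all }\lambda\in\RR.
\end{equation}

\subsection{Convex cocompact surfaces}\label{s:cc}
Let $\gamma$ run over the oriented closed geodesics of $\Gamma\backslash\HH$, including iterates. Write $T_\gamma$ for the length and $T_\gamma^\#$ for the primitive length. Put
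$$\mm_\Gamma=\sum_\gamma\frac{T_\gamma^\#}{1-e^{-T_\gamma}}\,\delta_{T_\gamma}.$$
If $\gamma$ corresponds to an element with trace $\pm x$, where $x>2$, then $x=2\cosh(T_\gamma/2)$.

Let $\Zcal_\Gamma$ be the set of zeros of the Selberg zeta function. We use the following standard facts, all of which are presented in \cite{Bo}.
\begin{itemize}
\item $\Zcal_\Gamma$ consists of the resonances together with topological zeros at the nonpositive integers \cite{PP}. In each strip, its counting function therefore differs from $N_\Gamma$ by $O(1)$.
\item All zeros have $\Re z\le\delta$, and only finitely many have $\Re z>1/2$.
\item The number of zeros with $|z|\le r$ is $O(r^2)$, and $\mm_\Gamma=\sum_{z\in\Zcal_\Gamma}e^{z\tau}$ as distributions on $\tau>0$ \cite{GZ97,GZ99}.
\item The bound (T2) holds with $b=1+\delta$ \cite{Zw,GLZ}.
\item The number of primitive closed geodesics of length at most $t$ is asymptotic to $e^{\delta t}/(\delta t)$ \cite{La}.
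\end{itemize}
The last fact implies that for large $t$,
\begin{equation}\label{e:pgt}
\mm_\Gamma([t-\tfrac12,t+\tfrac12])\ge c\,e^{\delta t}.
\end{equation}

\begin{lem}\label{l:pair1}
$(\mm_\Gamma,\Zcal_\Gamma)$ is a trace pair with $p=\delta$, $b=1+\delta$ and $g=1/2$. One may also take any $g>G(\Gamma)$.
\end{lem}
\begin{proof}
Only (T3) remains to be checked. If $\Re z\le-A$, three integrations by parts give
$$|\tilde f(z)|\le2e^{-A(t-1)}|z|^{-3}\|f\|_{C^3}.$$
The sum of $|z|^{-3}$ over the zeros with $|z|\ge1$ converges, so (T3) holds with $d=3$.
\end{proof}

\subsection{Geodesic flows on closed surfaces}
Let $\Sigma$ be a closed oriented surface of curvature at most $-1$. Its geodesic flow is a contact Anosov flow on a $3$-manifold, and every $\mu\in\Res(P)$ has $\Im\mu\le0$. Let $\mathcal P_\gamma$ be the linearized Poincar\'e map of a closed orbit $\gamma$. We use three results.
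\begin{itemize}
\item The local trace formula \cite{JZ,JT2}, see also \cite{JT}. For each $A>0$,
$$\sum_{\Im\mu>-A}e^{-i\mu\tau}+F_A(\tau)=\sum_\gamma\frac{T_\gamma^\#\,\delta_{T_\gamma}}{|\det(I-\mathcal P_\gamma)|},\quad\tau>0.$$
Here $F_A\in\mathcal S'(\RR)$ is supported in $[0,\infty)$. Its Fourier--Laplace transform is holomorphic and $O(\langle|\lambda|\rangle^{8})$ in $\Im\lambda<A-\frac12$.
\item For each $A$, there are $O(T^2)$ resonances with $\Im\mu>-A$ and $|\Re\mu|\le T$ \cite{DDZ}.
\item For each $\epsilon>0$, only finitely many resonances have $\Im\mu>-\frac12\lambda_0+\epsilon$, where $\lambda_0$ is the minimal exponential growth rate of the unstable Jacobian \cite{Ts,NZ}. The curvature bound gives $\lambda_0\ge1$.
\end{itemize}
Define
$$\mm_\Sigma=\sum_\gamma\frac{e^{T_\gamma}T_\gamma^\#}{|\det(I-\mathcal P_\gamma)|}\,\delta_{T_\gamma},\qquad\Zcal_\Sigma=\{1-i\mu:\mu\in\Res(P)\}.$$

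\begin{lem}\label{l:pair2}
$(\mm_\Sigma,\Zcal_\Sigma)$ is a trace pair with $p=1$, $b=2$ and any $g>1/2$.
\end{lem}
\begin{proof}
We have $\Re(1-i\mu)=1+\Im\mu$, so (T1) and (T2) follow from the results above. For (T3), pair the local trace formula, with $A+1$ in place of $A$, with $e^\tau f(\tau)$. Write the remainder by Parseval's formula and move the contour to $\Im\lambda=A$. On that line,
$$\Big|\int e^\tau f(\tau)e^{i\lambda\tau}\,d\tau\Big|\le C_Ae^{-(A-1)t}\langle\Re\lambda\rangle^{-10}\|f\|_{C^{10}}.$$
This gives (T3) with $d=10$.
\end{proof}

\section{Lower bound with an explicit exponent}\label{s:explicit}

In this section we prove the following statement.

\begin{prop}\label{p:explicit}
Let $(\mm,\Zcal)$ be a trace pair. Assume that $\mm\ge c_0\mm_{\Gamma'}$ for some $c_0>0$ and some $\Gamma'$ of arithmetic type, with limit set of dimension $\delta'$. Put $\kappa=1+2(p-\delta')$. Then for every
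\begin{equation}\label{e:sigma}
\sigma<p+\frac12-\frac\kappa2\Big(b+\frac12\Big)
\end{equation}
there is $c>0$ such that for all large $T$,
$$N(\sigma,T)\ge c\,T^{\frac12+\frac{2(\delta'-g)}\kappa}.$$
\end{prop}

By \eqref{e:mass} and \eqref{e:pgt} we have $p\ge\delta'$, so $\kappa\ge1$.

\subsection{A positive kernel adapted to the traces}

\begin{lem}\label{l:kernel}
There are $c_1,Q_0>0$ such that for every $Q\ge Q_0$ there is a finite sum
$$\mathcal K(x)=1+\sum_{\alpha\in\mathcal B}c_\alpha e^{2\pi i\alpha x}$$
with the following properties.
\begin{itemize}
\item[(a)] We have $0\le c_\alpha\le1$ and $1\le|\alpha|\le Q$ for $\alpha\in\mathcal B$. Distinct points of $\mathcal B$ are at distance at least $1$.
\item[(b)] $\mathcal K\ge0$ on $\RR$.
\item[(c)] $\mathcal K(x)\ge c_1Q$ whenever $x$ is the trace of an element of $\Gamma'$.
\end{itemize}
\end{lem}
\begin{proof}
Let $n=[F:\QQ]$. The embeddings of $F$ realize $\mathcal O_F$ as a lattice in $\RR^n$; we take the inclusion as the first coordinate. There is $R$ such that every cube of side $R$ contains a lattice point. For large $Q$, the box $[0,Q]\times[0,R]^{n-1}$ therefore contains at least $Q/(3R)$ lattice points.

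By the pigeonhole principle, we can find a set $\mathcal A$ of at least $cQ$ of these points whose last $n-1$ coordinates lie in a single cube of side $1/(12n)$. Put
$$\mathcal K(x)=\frac1{|\mathcal A|}\Big|\sum_{a\in\mathcal A}e^{2\pi iax}\Big|^2,\qquad\mathcal B=(\mathcal A-\mathcal A)\setminus\{0\}.$$
Property (b) is clear, and so are the bounds $0\le c_\alpha\le1$ and $|\alpha|\le Q$.

The difference of two distinct points of $\mathcal A-\mathcal A$ is a nonzero algebraic integer. Its last $n-1$ coordinates have modulus at most $1$, and its norm has modulus at least $1$. So the difference itself has modulus at least $1$. This proves (a).

Let $x$ be a trace and $\alpha\in\mathcal A-\mathcal A$. Since $\operatorname{Tr}_{F/\QQ}(\alpha x)\in\ZZ$,
$$\operatorname{dist}(\alpha x,\ZZ)\le\sum_{\iota\ne\mathrm{id}}|\iota(\alpha)\iota(x)|\le\frac{2(n-1)}{12n}\le\frac16.$$
Hence $\cos(2\pi\alpha x)\ge1/2$, and $\mathcal K(x)\ge|\mathcal A|/2$. This proves (c).
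\end{proof}

\subsection{The test function}
For large $t$, put
$$Y=e^{t/2},\qquad Q=C_1e^{(p-\delta')t},\qquad E=QY=C_1Y^\kappa,$$
where $C_1\ge\max(Q_0,1)$ is a constant to be fixed shortly. Define
$$f(\tau)=\phi(\tau-t)\big(\mathcal K(2\cosh(\tau/2))-1\big).$$
By Lemma \ref{l:kernel}(b), we only decrease the integral of $\phi(\tau-t)\mathcal K(2\cosh(\tau/2))$ when we replace $\mm$ by $c_0\mm_{\Gamma'}$. By Lemma \ref{l:kernel}(c), \eqref{e:pgt} and \eqref{e:mass},
$$\int f\,d\mm\ge c\,Qe^{\delta't}-Ce^{pt}=(cC_1-C)e^{pt},$$
where $c$ and $C$ do not depend on $C_1$. We fix $C_1$ so large that
\begin{equation}\label{e:geom}
\int f\,d\mm\ge e^{pt}=Y^{2p}.
\end{equation}

\begin{lem}\label{l:osc}
There is $C_0\ge1$ with the following property. For all $A\ge1$, $J\ge0$ and $-A<\Re z\le p$,
\begin{equation}\label{e:vdc}
|\tilde f(z)|\le C_A\,e^{t\Re z}E^{1/2}Y^{-1}.
\end{equation}
If in addition $|\Im z|\notin[Y/C_0,C_0E]$, then
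\begin{equation}\label{e:nonstat}
|\tilde f(z)|\le C_{A,J}\,Qe^{pt}(Y+|\Im z|)^{-J}.
\end{equation}
Moreover, $\|f\|_{C^d}\le CQE^d$.
\end{lem}
\begin{proof}
We have
$$\tilde f(z)=e^{tz}\sum_{\alpha\in\mathcal B}c_\alpha I_\alpha,\qquad I_\alpha=\int\phi(v)e^{v\Re z}e^{i\Phi_\alpha(v)}\,dv,$$
where
$$\Phi_\alpha(v)=4\pi\alpha\cosh\frac{t+v}2+v\Im z.$$
On $[-1,1]$, the functions $|\Phi_\alpha'-\Im z|$ and $|\Phi_\alpha''|$ lie between $|\alpha|Y/C$ and $C|\alpha|Y$. All higher derivatives of $\Phi_\alpha$ are $O(|\alpha|Y)$.

Van der Corput's lemma \cite[Chapter VIII]{St} gives $|I_\alpha|\le C_A(|\alpha|Y)^{-1/2}$. By Lemma \ref{l:kernel}(a),
$$\sum_{\alpha\in\mathcal B}|\alpha|^{-1/2}\le4Q^{1/2}.$$
Since $Q^{1/2}Y^{-1/2}=E^{1/2}Y^{-1}$, this proves \eqref{e:vdc}.

If $C_0$ is large and $|\Im z|\notin[Y/C_0,C_0E]$, then $|\Phi_\alpha'|\ge c(|\alpha|Y+|\Im z|)$ on $[-1,1]$ for every $\alpha\in\mathcal B$. Repeated integration by parts and $|\mathcal B|\le2Q$ give \eqref{e:nonstat}. The last claim follows by differentiating each term of $f$.
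\end{proof}

\subsection{Proof of the lower bound}
Fix $\sigma$ as in \eqref{e:sigma}. Choose $A>\max(1,-\sigma)$ so large that $e^{-(A-1)t}QE^d=o(1)$. We insert $f$ in (T3), whose remainder is then $o(1)$, and split the sum over $z$ into three parts.

\emph{Points with $|\Im z|\notin[Y/C_0,C_0E]$.} By \eqref{e:nonstat} with $J$ large and (T2), they contribute $o(1)$. For large $t$ they include the finitely many points with $\Re z>g$.

\emph{Remaining points with $\Re z\le\sigma$.} By \eqref{e:vdc} and (T2), they contribute at most
$$CE^b\,Y^{2\sigma}E^{1/2}Y^{-1}\le CY^{\kappa(b+\frac12)+2\sigma-1}.$$
This is $o(Y^{2p})$ by \eqref{e:sigma}.

\emph{Remaining points with $\Re z>\sigma$.} They have $\Re z\le g$, so they contribute at most
$$CN(\sigma,C_0E)\,Y^{2g-1}E^{1/2}.$$

We compare with \eqref{e:geom} and use $2p+1=\kappa+2\delta'$. For large $t$ this gives
$$N(\sigma,C_0E)\ge c\,Y^{2p+1-2g}E^{-1/2}\ge c\,E^{\frac12+\frac{2(\delta'-g)}\kappa}.$$
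As $t$ varies, $T=C_0E$ takes all large real values. This proves Proposition \ref{p:explicit}.\qed

\section{Lower bound from length multiplicities}\label{s:mult}

The exponent in Proposition \ref{p:explicit} deteriorates when $p$ is much larger than $\delta'$. The next criterion has no such restriction, at the price of a small and inexplicit gain.

\begin{prop}\label{p:criterion}
Let $(\mm,\Zcal)$ be a trace pair. Let $\Gamma'$ be an algebraic convex cocompact group, and let $\mathcal L$ be the set of lengths of its closed geodesics, including iterates. Assume that for some $\rho>g$ and all large $t$,
\begin{equation}\label{e:rho}
\sum_{\ell\in\mathcal L,\ |\ell-t|\le1/2}\mm(\{\ell\})^2\ge c\,e^{2\rho t}.
\end{equation}
Then there are $\sigma\in\RR$, $\theta>1$ and $c>0$ such that $N(\sigma,T)\ge cT^\theta$ for all large $T$.
\end{prop}

Put $\mathcal L_t=\mathcal L\cap[t-1,t+1]$; this is a set without multiplicities. Fix an even Schwartz function $\psi\ge0$ whose Fourier transform satisfies
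$$\hat\psi\ge0,\qquad\hat\psi(0)=1,\qquad\operatorname{supp}\hat\psi\subset(-1,1).$$
For instance, take a multiple of $\hat\chi^2$, where $\chi\in C_c^\infty((-\frac12,\frac12))$ is even, nonnegative and not zero. For $E\ge1$, let
$$d\omega_E(\lambda)=E^{-1}\psi(\lambda/E)\,d\lambda.$$
This is a probability measure.

\subsection{Additive relations between lengths}
After a conjugation, $\Gamma'\subset PSL_2(F)$ for a number field $F\subset\RR$, see \cite[\S3.2]{MR}. For $\ell\in\mathcal L$ put
$$\varepsilon_\ell=e^{\ell/2}>1,\qquad F_\ell=F(\varepsilon_\ell)\subset\RR.$$
The numbers $\varepsilon_\ell^{\pm1}$ are the roots of $y^2-xy+1$, where $\pm x\in F$ is a trace. So either $F_\ell=F$, or $F_\ell$ is quadratic over $F$ and its nontrivial automorphism inverts $\varepsilon_\ell$.

\begin{lem}\label{l:relations}
Let $t\ge2$ and $k\ge1$. Let $\ell_1,\dots,\ell_{2k}\in\mathcal L_t$, and put
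$$\Theta=(\ell_1+\dots+\ell_k)-(\ell_{k+1}+\dots+\ell_{2k}).$$
\begin{itemize}
\item[(a)] If $\Theta\ne0$, then $|\Theta|\ge e^{-\nu_kt}$, where $\nu_k$ depends only on $k$ and $\Gamma'$.
\item[(b)] If $\Theta=0$, then each field in the list $F_{\ell_1},\dots,F_{\ell_{2k}}$ occurs at least twice.
\item[(c)] There are constants $C,r$, depending only on $\Gamma'$, such that every field equals $F_\ell$ for at most $Ct^r$ lengths $\ell\in\mathcal L_t$.
\end{itemize}
\end{lem}
\begin{proof}
Fix a finite symmetric generating set of $\Gamma'$. Choose a positive integer $D$ such that the entries of the generators lie in $D^{-1}\mathcal O_F$.

Since $\Gamma'$ is convex cocompact, its orbit map is a quasi-isometric embedding, and all closed geodesics lie in the compact core. Hence every $\ell\in\mathcal L_t$ comes from a word of length at most $m$, where $m\le Ct$. The trace $x$ of this word satisfies $D^mx\in\mathcal O_F$, and all its conjugates have modulus at most $e^{Ct}$. It follows that
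\begin{equation}\label{e:height}
\begin{gathered}
D^m\varepsilon_\ell^{\pm1}\text{ are algebraic integers,}\\
\text{all conjugates of }\varepsilon_\ell^{\pm1}\text{ have modulus at most }e^{Ct}.
\end{gathered}
\end{equation}

(a) Let $\Pi=\prod_{j\le k}\varepsilon_{\ell_j}$ and $\Pi'=\prod_{j>k}\varepsilon_{\ell_j}$. If $\Theta\neq0$, then $D^{km}(\Pi-\Pi')$ is a nonzero algebraic integer. Its degree is at most $4^k[F:\QQ]$, and its conjugates have modulus at most $e^{Ckt}$. Its norm has modulus at least $1$, so $|\Pi-\Pi'|\ge e^{-C_kt}$. Since $|\Pi-\Pi'|\le\max(\Pi,\Pi')|\Theta|$, claim (a) follows.

(b) Group the factors of $\Pi/\Pi'=1$ according to their fields. This gives $\prod_Lw_L=1$, where $L$ runs over the distinct fields in the list and $w_L>0$.

Let $H$ be the Galois group over $F$ of the compositum of these fields. Let $\chi_L:H\to\{\pm1\}$ be the character whose kernel fixes $L$; it is trivial if $L=F$. The characters $\chi_L$ are distinct, and $h(w_L)=w_L^{\chi_L(h)}$ for $h\in H$. By orthogonality of characters,
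$$1=\prod_{h\in H}h\Big(\prod_{L'}w_{L'}\Big)^{\chi_L(h)}=w_L^{|H|}.$$
Thus $w_L=1$ for every $L$. If $L$ occurred only once, then $w_L$ would equal $\varepsilon_{\ell_j}^{\pm1}\ne1$ for some $j$. This proves (b).

(c) Let $L$ be a field of the form $F_\ell$, so that $[L:\QQ]\le2[F:\QQ]$. Let $S$ be the set of places of $L$ that are infinite or divide $D$. Its size is bounded by a constant $r$ independent of $L$. We normalize the absolute values so that they extend the standard ones on $\QQ$.

By \eqref{e:height}, each $\varepsilon_\ell$ with $\ell\in\mathcal L_t$ and $F_\ell=L$ is an $S$-unit, and the vector $(\log|\varepsilon_\ell|_v)_{v\in S}$ lies in $[-Ct,Ct]^S$.

The ratio of two distinct such numbers is positive and different from $1$, so it is not a root of unity. By the theorems of Northcott and Kronecker, its Weil height is bounded below by a positive constant depending only on $[F:\QQ]$. The corresponding vectors are therefore separated by a constant independent of $L$ and $t$. There are at most $Ct^r$ of them.
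\end{proof}

\subsection{Moment estimates}

\begin{lem}\label{l:moments}
Let $k\ge1$, $t\ge2$ and $E\ge\max(1,e^{\nu_kt})$. For any nonnegative numbers $(a_\ell)_{\ell\in\mathcal L_t}$,
$$\int\Big|\sum_{\ell\in\mathcal L_t}a_\ell e^{i\lambda\ell}\Big|^{2k}d\omega_E(\lambda)\le C_kt^{rk}\Big(\sum_{\ell\in\mathcal L_t}a_\ell^2\Big)^k.$$
\end{lem}
\begin{proof}
The left hand side equals $\sum a_{\ell_1}\cdots a_{\ell_{2k}}\hat\psi(E\Theta)$. By Lemma \ref{l:relations}(a), only the terms with $\Theta=0$ are nonzero.

Put $B_L=\sum_{F_\ell=L}a_\ell$. By Lemma \ref{l:relations}(b), the sum is at most
$$\sum_{\mathcal I}\ \prod_{I\in\mathcal I}\ \sum_LB_L^{|I|},$$
where $\mathcal I$ runs over the partitions of $\{1,\dots,2k\}$ into blocks $I$ of size at least two. For $j\ge2$ we have $\sum_LB_L^j\le(\sum_LB_L^2)^{j/2}$. So the sum is at most $C_k(\sum_LB_L^2)^k$.

Finally, Lemma \ref{l:relations}(c) and the Cauchy--Schwarz inequality give $\sum_LB_L^2\le Ct^r\sum_\ell a_\ell^2$.
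\end{proof}

We now obtain a lower bound for the $L^1$ norm of $u_t$. Nothing is assumed about the part of $\mm$ outside $\mathcal L$, except that it is nonnegative and satisfies \eqref{e:mass}.

\begin{lem}\label{l:L1}
Assume \eqref{e:rho}. For every $\eta>0$ there is $\nu_0>0$ such that for all large $t$ and all $E\ge e^{\nu_0t}$,
$$\int|u_t|\,d\omega_E\ge c\,e^{(\rho-\eta)t}.$$
\end{lem}
\begin{proof}
For $\ell\in\mathcal L_t$, let $a_\ell=\phi(\ell-t)\mm(\{\ell\})$. Put
$$\|a\|=\Big(\sum_\ell a_\ell^2\Big)^{1/2},\qquad W(\lambda)=\|a\|^{-1}\sum_\ell a_\ell e^{i\lambda\ell}.$$
By \eqref{e:rho}, $\|a\|\ge ce^{\rho t}$. Since $\hat\psi\ge0$ and $\mm\ge0$, we may keep only the atom at $\tau=\ell$ in each integral below:
\begin{equation}\label{e:pos}
\int u_tW\,d\omega_E=\|a\|^{-1}\sum_\ell a_\ell\int\phi(\tau-t)\hat\psi(E(\tau-\ell))\,d\mm(\tau)\ge\|a\|.
\end{equation}

Choose $k$ with $(2k-1)\eta>p-\rho$, and put $\nu_0=\max(\nu_k,1)$. By \eqref{e:mass} and Lemma \ref{l:moments},
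\begin{align*}
\int_{|W|>e^{\eta t}}|u_tW|\,d\omega_E&\le Ce^{pt}e^{-(2k-1)\eta t}\int|W|^{2k}\,d\omega_E\\
&\le C_kt^{rk}e^{(p-(2k-1)\eta)t}=o(e^{\rho t}).
\end{align*}
For large $t$, the set $\{|W|\le e^{\eta t}\}$ therefore contributes at least $\|a\|/2$ to \eqref{e:pos}. This contribution is at most $e^{\eta t}\int|u_t|\,d\omega_E$, which proves the lemma.
\end{proof}

\subsection{Proof of the criterion}
Put $\eta=(\rho-g)/3$, and let $\nu_0$ be given by Lemma \ref{l:L1}. Choose
$$\nu>\max(\nu_0,\ p-\rho+\eta),\qquad A>\max(1,\ 1+\nu d-\rho+\eta).$$
Put $E=e^{\nu t}$ and $T=e^{(\nu+\eta)t}$.

For real $y$ and $\lambda$ we have $\langle y/E\rangle\le2\langle\lambda/E\rangle\langle\lambda-y\rangle$. Hence
$$\int\langle\lambda-y\rangle^{-J-2}\,d\omega_E(\lambda)\le C_JE^{-1}\langle y/E\rangle^{-J}.$$
We integrate \eqref{e:ut}, with $J+2$ in place of $J$, and apply Lemma \ref{l:L1}. This gives
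\begin{equation}\label{e:final}
c\,Ee^{(\rho-\eta)t}\le C\sum_{\Re z>-A}e^{t\Re z}\langle\Im z/E\rangle^{-J}+Ce^{-(A-1)t}E^{d+1}.
\end{equation}

The last term is negligible compared with the left hand side, by the choice of $A$. The finitely many points with $\Re z>g$ contribute $O(e^{pt})$, which is negligible by the choice of $\nu$.

By (T2) and a dyadic decomposition, for $J$ large,
$$\sum_{\Re z>-A,\ |\Im z|>T}\langle\Im z/E\rangle^{-J}\le C\sum_{j\ge0}(2^jT)^b(2^je^{\eta t})^{-J}\le C.$$
So the points with $\Re z\le g$ contribute at most $Ce^{gt}(N(-A,T)+1)$. For large $t$, \eqref{e:final} now gives
$$N(-A,T)\ge c\,Ee^{(\rho-g-\eta)t}=c\,e^{(\nu+2\eta)t}=c\,T^\theta,\qquad\theta=\frac{\nu+2\eta}{\nu+\eta}>1.$$
As $t$ varies, $T$ takes all large real values. This proves Proposition \ref{p:criterion}.\qed

\section{Surfaces with an arithmetic piece}\label{s:proofs}

\subsection{From a piece to the whole surface}

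\begin{lem}\label{l:dominate}
In the setting of Theorem \ref{t:contain} we have $\mm_\Gamma\ge c_0\mm_{\Gamma'}$ for some $c_0>0$. In the setting of Theorem \ref{t:closed} we have $\mm_\Sigma\ge c_0\mm_{\Gamma'}$ for some $c_0>0$.
\end{lem}
\begin{proof}
In both cases there is an isometric immersion $j$ of the compact convex core of $\Gamma'\backslash\HH$ into the ambient surface. In the first case it is the restriction of the covering map. By compactness, $j$ is at most $D_0$-to-one for some $D_0$.

Fix $\tau>0$. The unit vectors of period $\tau$ for the geodesic flow of $\Gamma'\backslash\HH$ lie over the core. They form a finite union of closed orbits, of total length $\sum_{T_{\gamma'}=\tau}T_{\gamma'}^\#$. The differential of $j$ maps them to vectors of period $\tau$. It commutes with the flows and is at most $D_0$-to-one. Hence
$$\sum_{T_{\gamma'}=\tau}T_{\gamma'}^\#\le D_0\sum_\gamma T_\gamma^\#,$$
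where $\gamma$ runs over the closed orbits of period $\tau$ in the image. This proves the first claim.

For the second claim, the curvature of $\Sigma$ equals $-1$ along each such $\gamma$. Therefore
$$|\det(I-\mathcal P_\gamma)|=e^\tau(1-e^{-\tau})^2\le e^\tau(1-e^{-\tau}).$$
So the weight of $\gamma$ in $\mm_\Sigma$ is at least $T_\gamma^\#/(1-e^{-\tau})$.
\end{proof}

The following count of multiplicities is the one used in \cite{LS,JN10}.

\begin{lem}\label{l:mult}
If $\Gamma'$ is of arithmetic type and $\mm\ge c_0\mm_{\Gamma'}$, then \eqref{e:rho} holds with $\rho=\delta'-1/4$.
\end{lem}
\begin{proof}
The difference of two distinct traces is a nonzero element of $\mathcal O_F$ whose other conjugates have modulus at most $4$. So the difference has modulus at least $4^{1-[F:\QQ]}$. Since traces are $2\cosh(\ell/2)$, the interval $[t-\frac12,t+\frac12]$ contains at most $Ce^{t/2}$ distinct lengths. By \eqref{e:pgt}, these lengths carry mass at least $ce^{\delta't}$. The Cauchy--Schwarz inequality gives the claim.
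\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{t:thin}]
Apply Proposition \ref{p:explicit} to the pair of Lemma \ref{l:pair1}, with $\Gamma'=\Gamma$. Here $p=\delta'=\delta$, $\kappa=1$, $b=1+\delta$ and $g=1/2$. Condition \eqref{e:sigma} becomes $\sigma<\delta/2-1/4$, and the exponent is $2\delta-1/2$. The topological zeros change the count by $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:contain}]
Use the pair of Lemma \ref{l:pair1} with $g=1/2$. By Lemmas \ref{l:dominate} and \ref{l:mult}, condition \eqref{e:rho} holds with $\rho=\delta'-1/4>1/2$. Proposition \ref{p:criterion} gives \eqref{e:super}.

Proposition \ref{p:explicit} gives the explicit exponent. That exponent exceeds $1$ exactly when $3\delta'-\delta>3/2$. This holds if $\delta'\ge5/6$, because $\delta<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:closed}]
Use the pair of Lemma \ref{l:pair2} with $1/2<g<\delta'-1/4$. Lemmas \ref{l:dominate} and \ref{l:mult} and Proposition \ref{p:criterion} give a superlinear bound for $\Zcal_\Sigma$. The region $\Re z>\sigma$, $|\Im z|\le T$ corresponds to $\Im\mu>\sigma-1$, $|\Re\mu|\le T$.

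For the explicit exponent, apply Proposition \ref{p:explicit} with $p=1$, $\kappa=3-2\delta'$ and $g$ close to $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dichotomy}]
Suppose that $G(\Gamma)<\delta/2$. Use the pair of Lemma \ref{l:pair1} with $G(\Gamma)<g<\delta/2$, and take $\Gamma'=\Gamma$. Every atom of $\mm_\Gamma$ has mass at least the length of the shortest closed geodesic. By \eqref{e:pgt}, condition \eqref{e:rho} then holds with $\rho=\delta/2>g$. Proposition \ref{p:criterion} applies.
\end{proof}

\section{Further discussions}\label{s:further}

\subsection{Groups of arithmetic type with large limit set}\label{s:examples}
Let $\Lambda_0$ be the bottom of the spectrum of $\Gamma\backslash\HH$. If $\Lambda_0<1/4$, then $\delta>1/2$ and $\Lambda_0=\delta(1-\delta)$ \cite{Pa,Bo}. In particular, $\Lambda_0<3/16$ implies $\delta>3/4$.

\begin{lem}\label{l:rayleigh}
If the convex core has area $a$ and total boundary length $L$, then
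$$\Lambda_0\le\frac{16L}{21a+36L}.$$
\end{lem}
\begin{proof}
Take the function equal to $1$ on the core and to $e^{-2r/3}$ on the funnels, where $r$ is the distance to the core. The set at distance $r$ has length $L\cosh r$, and
$$\int_0^\infty e^{-4r/3}\cosh r\,dr=\frac{12}7.$$
The Rayleigh quotient of this function is $\frac49\cdot\frac{12}7L\big/(a+\frac{12}7L)$.
\end{proof}

\emph{The group $\Gamma_\star$.} Let $U,V$ be the generators in \eqref{e:star}. Then
$$(\tr U,\tr V,\tr UV)=(3,3,4),\qquad\tr[U,V]=3^2+3^2+4^2-3\cdot3\cdot4-2=-4.$$
The three traces exceed $2$ and the trace of the commutator is less than $-2$. By Fricke's description of the one-holed torus \cite{Go}, $\Gamma_\star$ is convex cocompact and its core is a torus with one geodesic boundary component. The core has area $2\pi$, and its boundary length $L$ satisfies $2\cosh(L/2)=4$. Thus $L=2\log(2+\sqrt3)<2.634$.

Every trace is a polynomial with integer coefficients in $\tr U$, $\tr V$ and $\tr UV$ \cite{Go}. So $\Gamma_\star$ is of arithmetic type. Lemma \ref{l:rayleigh} gives $\Lambda_0<0.186<3/16$, and hence $\delta>3/4$.

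A surface of positive genus with funnels contains a one-holed torus. Choose Fenchel--Nielsen coordinates adapted to it, and fix the three coordinates of that torus at their values for $\Gamma_\star$. This defines the codimension three submanifold mentioned after Theorem \ref{t:contain}.

\emph{Exponents close to $3/2$.} Take a closed hyperbolic surface whose group has integer traces. For example, take a torsion-free subgroup of finite index in the norm one units of an order in an indefinite quaternion division algebra over $\QQ$. Cut the surface along a nonseparating simple closed geodesic, and glue $k$ copies in a row.

The result is the convex core of a subgroup of the original group, so this subgroup is of arithmetic type. The area of the core grows linearly in $k$, while its boundary length is constant. By Lemma \ref{l:rayleigh}, $\delta\to1$ as $k\to\infty$. The exponent in \eqref{e:thin} then tends to $3/2$, and so do the explicit exponents in Theorems \ref{t:contain} and \ref{t:closed}.

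\subsection{Closed surfaces with overlapping bands}
Fix $\Lambda>3$ and a small $\eta>0$. Let $q$ be a smooth function with $1\le q\le\Lambda^2$, equal to $1$ for $r\le0$ and to $\Lambda^2$ for $r\ge\eta$. Solve
$$w''=qw,\qquad w(0)=1,\qquad w'(0)=0.$$
To the core of $\Gamma_\star\backslash\HH$, attach the cylinder $[0,\eta]\times(\RR/\ZZ)$ with the metric $dr^2+L^2w(r)^2dy^2$. Its curvature is $-q\le-1$.

For $r\ge\eta$ we have $w(r)=a\cosh(\Lambda(r-r_1))$ with $r_1<\eta$. Moreover $a\to1$ and $r_1\to0$ as $\eta\to0$. Take a one-holed torus of constant curvature $-\Lambda^2$ with geodesic boundary of length $aL$. For small $\eta$, its boundary collar of width $\eta-r_1$ is embedded, by the collar lemma. Remove this collar and glue the rest to the free end of the cylinder.

This gives a smooth surface of genus two to which Theorem \ref{t:closed} applies. It has closed geodesics with Lyapunov exponent $1$ and closed geodesics with Lyapunov exponent $\Lambda$. The first band in the sense of \cite{FT} reaches down to $\Im\mu=-\Lambda/2$, and the second reaches up to $\Im\mu=-3/2$, so the two overlap. Theorem \ref{t:closed} continues to apply after any change of the metric outside the core that keeps the curvature at most $-1$.

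\subsection{The fractal Weyl law}
For $\Gamma$ of arithmetic type with $\delta>1/2$ and $\sigma<\delta/2-1/4$, Proposition \ref{p:explicit} and \cite{Zw} give
$$c\,T^{2\delta+\frac12-2g}\le N_\Gamma(\sigma,T)\le C\,T^{1+\delta}\qquad\text{for every } g\in(G(\Gamma),\tfrac12].$$
Bourgain--Dyatlov \cite{BD} proved that $G(\Gamma)<1/2$. So the exponent in \eqref{e:thin} can always be raised by a positive amount depending on $\Gamma$. The Jakobson--Naud conjecture would give the exponent $\delta+\frac12-\epsilon$ for every $\epsilon>0$. This is superlinear for all $\delta>1/2$, but it is still below $1+\delta$.

The remaining loss comes from taking absolute values on the spectral side of the trace formula. For a closed arithmetic surface, the same proof gives the exponent $3/2$, while Weyl's law gives $2$. Reaching $1+\delta$ would require information about cancellation between resonances, which the present method does not provide.

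\end{document}
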